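\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\con}{\smallfrown}
\newcommand{\ee}{\varepsilon}
\newcommand{\sbs}{\mathrm{SB}}
\newcommand{\sd}{\mathrm{SD}}
\newcommand{\sz}{\mathrm{Sz}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\uuu}{\mathcal{U}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Existence and definability of preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext[1]{2020 \textit{Mathematics Subject Classification}: 46B10, 46B03, 03E15.}
\footnotetext[2]{\textit{Key words}: separable dual spaces, analytic classes of Banach spaces,
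universal spaces, Szlenk index, complemented subspaces.}

\begin{abstract}
We construct an analytic class of separable dual Banach spaces whose members cannot all be embedded
into one separable dual space. In particular, preduals cannot be chosen in an analytic way.
We also construct a complemented subspace of a separable dual space which is not isomorphic to a dual space.
\end{abstract}

\maketitle


\section{Introduction}

\noindent \textbf{(A)} Let $\sbs$ be the standard Borel space of separable Banach spaces, coded as
closed subspaces of $C(2^\nn)$ (see \cite{Bos}), and let $\sd$ be its subset of spaces with separable dual.
Following S. A. Argyros and P. Dodos \cite{AD}, a class $\mathcal{C}\subseteq\sbs$ is called
\textit{strongly bounded} if for every analytic $A\subseteq\mathcal{C}$ some member of $\mathcal{C}$
contains an isomorphic copy of every member of $A$. For such a class, universality problems reduce to
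questions of definability. The class $\sd$ and the class of separable reflexive spaces are strongly
bounded \cite{DF}, and so is the class of non-universal spaces \cite{D2}.

In \cite{D1}, Dodos asked how analytic classes behave under duality, and proved the following.
\medskip

\noindent \textit{The spaces isomorphic to duals of members of an analytic subset of $\sd$ form an analytic class.}
\medskip

\noindent He also showed that nothing of the kind holds in the opposite direction, since the isomorphic
preduals of $\ell_1$ do not form an analytic class.
\medskip

\noindent \textbf{(B)} This example shows that a space may have too many preduals. In a universality problem,
however, one predual for each space is enough, and for $\ell_1$ we may take $c_0$. So the basic issue is left open.
\begin{enumerate}
\item[\textbf{(P1)}] Let $A$ be an analytic class of separable dual spaces. Is there an analytic subset
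of $\sd$ containing a predual of each member of $A$? Is there, at least, a separable dual space
into which every member of $A$ embeds?
\end{enumerate}
Some natural classes do have such a universal space. For instance, B. Sari \cite{Sa} recently found a separable
dual space containing the Lipschitz-free space of every separable uniformly discrete metric space.
We show that in general both parts of (P1) have a negative answer.
\begin{thm}
\label{t1} There exists an analytic class $A$ of separable dual Banach spaces such that no separable
dual space contains an isomorphic copy of every member of $A$. Thus neither the class of separable dual
spaces, nor the class of their subspaces, is strongly bounded.
\end{thm}
The class is indexed by the compact families of subsets of $\nn$. In the following statement $\sss_\xi$
is the Schreier family of order $\xi$ and $\sz$ is the Szlenk index.
\begin{prop}
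\label{p2} To every non-empty compact set $K\subseteq 2^\nn$ one can assign a separable Banach space
$Y_K$ so that the following hold.
\begin{enumerate}
\item[(1)] Every $Y_K$ is isometric to a dual space.
\item[(2)] The set of all $Y\in\sbs$ which are isometric to some $Y_K$ is analytic.
\item[(3)] If $1\leq\xi<\omega_1$ and $Y_{\sss_\xi}$ embeds isomorphically into a separable dual
space $Z^*$, then $\sz(Z)\geq\omega^\xi$.
\end{enumerate}
\end{prop}
Every point of $K$ gives rise to a finite-dimensional decomposition of $Y_K$. If $K$ has an infinite member,
then the corresponding decomposition is boundedly complete. If $K$ has no infinite member, then all of them are
boundedly complete, because the tree underlying the construction is well-founded. In the second case, however,
every separable dual containing $Y_K$ has to reproduce a large part of that tree in its weak* topology.
\medskip

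\noindent \textbf{(C)} Our second result concerns the existence of a predual for a single space. A Banach
space $Y$ is isomorphic to a dual if and only if it has a weak* closed complement in $Y^{**}$ (see \cite{Dix}).
An arbitrary complement is not enough, as $L_1$ shows. But $L_1$ fails the Radon--Nikod\'{y}m property and does not
embed into any separable dual. This leads to the following question, which seems to be folklore and to which we know
of no earlier answer.
\begin{enumerate}
\item[\textbf{(P2)}] Is every complemented subspace of a separable dual space isomorphic to a dual space?
\end{enumerate}
The answer is positive for $\mathcal{L}_1$-spaces, by a theorem of D. R. Lewis and C. Stegall \cite{LS}.
It is also positive when $Y^{**}/Y$ is reflexive, since reflexive subspaces are weak* closed. In general it is negative.
\begin{thm}
\label{t3} There exists a Banach space $Y$ with a shrinking basis such that $Y^{**}$ is separable and $Y$ is
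complemented in $Y^{**}$, but $Y$ is not isomorphic to any dual space.
\end{thm}
In particular, a space with the Radon--Nikod\'{y}m property which is complemented in its bidual need not be isomorphic to a dual.

The proofs of the two theorems are independent of each other, and they use several earlier ideas.
Indexing spaces by compact families, so that an infinite member makes the space simpler, comes from the
work of O. Kurka \cite{Ku}. Controlling weak* limits in an unknown dual superspace by finite configurations goes
back to P. W. McCartney and R. C. O'Brien \cite{MO}. Theorem \ref{t3} rests on the construction of R. C. James
\cite{J} and J. Lindenstrauss \cite{L}, which F. Cabello S\'{a}nchez and J. M. F. Castillo \cite{CC} have
used to show that being isomorphic to a dual is not a three-space property. The new point here is to perform
that construction relative to a subspace which is not weak* closed, and then to show that no perturbation
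repairs the defect.

\subsection{Notation} Banach spaces are real and $\nn=\{1,2,\dots\}$. We identify $2^\nn$ with the
set of all subsets of $\nn$. Intervals are intervals of $\nn$. For a weak* compact set $H\subseteq Z^*$ and $\ee>0$,
let $d_\ee(H)$ be the set of points of $H$ all of whose relative weak* neighborhoods have norm diameter
greater than $\ee$. Its iterates $d^\beta_\ee(H)$ are defined by taking intersections at limit ordinals. The Szlenk index \cite{Sz} is
\[ \sz(Z)=\sup_{\ee>0}\ \min\{\beta: d^\beta_\ee(B_{Z^*})=\varnothing\}, \]
and it is a countable ordinal whenever $Z^*$ is separable.

We need the following properties of the Schreier families $\sss_\xi$ $(1\leq\xi<\omega_1)$ of \cite{AA}.
Each $\sss_\xi$ is a compact family of finite sets, closed under taking subsets. It is \textit{spreading}: if
$\{k_1<\dots<k_r\}\in\sss_\xi$, $n_1<\dots<n_r$ and $n_i\geq k_i$ for all $i$, then $\{n_1,\dots,n_r\}\in\sss_\xi$.
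Finally, under end-extension $\sss_\xi$ is a well-founded tree whose root has rank $\omega^\xi$.
For descriptive set theory we refer to \cite{Ke}, and for bases and decompositions to \cite{LT}.


\section{Proof of Theorem \ref{t1}}

Fix a non-empty compact set $K\subseteq 2^\nn$. Let $U$ be the set of all finite sequences
$u=\big((m_1,j_1),\dots,(m_n,j_n)\big)$ of pairs of positive integers, the empty sequence included, such that
\begin{enumerate}
\item[(a)] $m_1<\dots<m_n$, $\ j_1<\dots<j_n$ and $m_i\leq j_i$ for all $i$;
\item[(b)] $\{m_1,\dots,m_n\}$ is contained in some member of $K$.
\end{enumerate}
We put $m(u)=m_n$, $j(u)=j_n$ and $m(\varnothing)=j(\varnothing)=0$. Then $U$ is a tree, and the subtrees
$U_j=\{u\in U: j(u)\leq j\}$ $(j\geq 0)$ are finite. For $u\neq\varnothing$ let $u^-$ be the
immediate predecessor of $u$, and set
\[ a_u=\big\{\sigma\in K: \sigma\cap\big(m(u^-),m(u)\big]\neq\varnothing\big\}. \]
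This is a clopen subset of $K$, and it is non-empty by (b).

Let $(\delta_u)$ be the unit vector basis of $\ell_1(U)$. For $j\geq 1$, let $F_j$ be the space of all
functions $g:K\to\ell_1(U_{j-1})$ such that $g(\sigma)$ depends only on $\sigma\cap[1,j]$, with the
supremum norm. The spaces $F_j$ are finite-dimensional and increasing. Their union $F$ consists of all
locally constant functions from $K$ to the finitely supported vectors of $\ell_1(U)$.
Form the algebraic direct sums
\[ W_j=\rr\oplus F_1\oplus\dots\oplus F_j \quad (j\geq 0), \qquad W=\bigcup_j W_j, \]
and let $\iota_j:F_j\to W$ be the inclusion of the $j$-th summand. Define vectors $e_u\in W_{j(u)}$ recursively
by $e_\varnothing=(1,0,0,\dots)$ and
\begin{equation}
\label{e1} e_u=e_{u^-}-\iota_{j(u)}\big(\one_{a_u}\delta_{u^-}\big).
\end{equation}
Let $\Theta$ be the linear map with $\Theta(\delta_u)=e_u$. The set
\[ D_j=\{\pm e_u: u\in U_j\}\cup\bigcup_{1\leq i\leq j}\iota_i(B_{F_i}) \]
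is compact, symmetric and spans $W_j$. We give $W_j$ the norm whose unit ball is the convex hull of $D_j$.
\begin{lem}
\label{l4} The norms of the spaces $W_j$ are compatible, and so they define a norm on $W$. For every $\sigma\in K$
there are norm one projections $P^\sigma_j$ of $W$ onto $W_j$ $(j\geq 0)$, with
$P^\sigma_iP^\sigma_j=P^\sigma_{\min\{i,j\}}$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $u\in U$ and let $v$ be its longest initial segment in $U_j$. Then
$P^\sigma_je_u=e_v$ if $\sigma\cap\big(m(v),m(u)\big]=\varnothing$, and $P^\sigma_je_u=0$ otherwise.
\item[(ii)] If $i>j$ and $g\in F_i$, then $P^\sigma_j\iota_i(g)=P^\sigma_j\Theta\big(g(\sigma)\big)$.
\end{enumerate}
Moreover, if $u=v^{\con}(m,j)$ and $u'=v^{\con}(m,j')$ belong to $U$ and $j<j'$, then $\|e_u-e_{u'}\|\geq 1$.
\end{lem}
\begin{proof}
Fix $\sigma\in K$. Define a projection $p_j:W_j\to W_{j-1}$ by
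\[ p_j\big(y+\iota_j(g)\big)=y+\Theta\big(g(\sigma)\big) \qquad (y\in W_{j-1},\ g\in F_j). \]
If $\|g\|\leq 1$, then $\Theta(g(\sigma))$ is in the absolutely convex hull of $\{e_u:u\in U_{j-1}\}$.
If $j(u)=j$, then by (\ref{e1}) the vector $p_je_u$ equals $e_{u^-}$ when $\sigma\notin a_u$, and $0$ when
$\sigma\in a_u$. So $p_j$ maps $D_j$ into the unit ball of $W_{j-1}$. As $D_{j-1}\subseteq D_j$,
the inclusion $W_{j-1}\subseteq W_j$ is isometric and $\|p_j\|=1$. Let $P^\sigma_j$ be equal to
$p_{j+1}\cdots p_n$ on $W_n$ for $n>j$. Then (ii) is clear, and (i) follows by induction on the length of $u$.

The first coordinate functional on $W$ is bounded by $1$ on every $D_j$ and equals $1$ at every $e_u$.
Hence $\|e_u\|=1$. For $u,u'$ as in the last assertion, pick $\tau\in a_u=a_{u'}$. By (i) we have
$P^\tau_j(e_u-e_{u'})=e_u$, and so $\|e_u-e_{u'}\|\geq 1$.
\end{proof}
We define $Y_K$ to be the completion of $W$. To show that it is a dual space we use the following standard fact.
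\begin{lem}
\label{l5} Let $Y$ be a separable closed subspace of a dual space $X^*$, and let $H\subseteq Y$ be weak* compact.
Then the weak* closed convex hull of $H$ is contained in $Y$.
\end{lem}
\begin{proof}
Every point of this hull is the weak* barycenter of a Radon probability measure on $H$. Since $Y$ is separable and
closed balls are weak* closed, the inclusion $H\to Y$ is Borel for the norm topology of $Y$. Hence it is
Bochner integrable. Its Bochner integral belongs to $Y$ and coincides with the barycenter.
\end{proof}
\begin{lem}
\label{l6} The space $Y_K$ is isometric to a dual space.
\end{lem}
\begin{proof}
Choose $\sigma\in K$, taking $\sigma$ infinite if $K$ has an infinite member, and write $P_j=P^\sigma_j$.
These are the partial sum projections of a monotone finite-dimensional decomposition of $Y_K$. Let $X$ be the
closed span of $\bigcup_jP_j^*(Y_K^*)$. Then $X^*$ is the space of all bounded sequences $(y_j)$ with
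$y_j\in W_j$ and $P_jy_{j+1}=y_j$, under the supremum norm. On bounded sets, its weak* topology is the metrizable topology of
coordinatewise convergence. We identify $Y_K$ isometrically with a subspace of $X^*$ through $y\mapsto(P_jy)$.
The ball $B_{X^*}$ is then the weak* closed convex hull of $D=\bigcup_jD_j$. We shall prove that $Y_K=X^*$.
\medskip

\noindent \textsc{Claim.} \textit{The set $L=\{\pm e_u:u\in U\}\cup\{0\}$ is weak* compact.}
\medskip

\noindent \textit{Proof of the claim.} Let $(u_n)$ be a sequence in $U$. Passing to a subsequence, we may assume
the following for every $j$. The longest initial segment of $u_n$ in $U_j$ is eventually equal to a fixed node $v_j$,
and the vector $P_je_{u_n}\in\{e_{v_j},0\}$ is eventually constant. The nodes $v_j$ form a chain.
If for every $j$ the eventual value is $0$, then $e_{u_n}\to 0$ weak*.

Otherwise, by Lemma \ref{l4}(i), there is $i$ such that $\sigma\cap\big(m(v_i),m(u_n)\big]=\varnothing$ for all large $n$.
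Then for every $j\geq i$ we have $P_je_{u_n}=e_{v_j}$ for all large $n$, and
\[ \sigma\cap\big(m(v_i),m(v_j)\big]=\varnothing. \]
Suppose that $(v_j)$ is not eventually constant. Then $m(v_j)\to\infty$, and so $\sigma$ is finite.
On the other hand, by (b) and the compactness of $K$, some member of $K$ contains all the integers $m(v_j)$
with $v_j\neq\varnothing$, and is therefore infinite. This contradicts the choice of $\sigma$. So $v_j=v$ for all large $j$, and
$e_{u_n}\to e_v$ weak*. \hfill $\lozenge$
\medskip

\noindent By Lemma \ref{l5}, the weak* closed convex hull $\widetilde L$ of $L$ is contained in $Y_K$.
Suppose that $i_n\to\infty$ and $g_n\in B_{F_{i_n}}$. Then $\Theta(g_n(\sigma))\in\widetilde L$ and, by Lemma \ref{l4}(ii),
the sequence $\iota_{i_n}(g_n)-\Theta(g_n(\sigma))$ is weak* null. As each $\iota_i(B_{F_i})$ is norm compact,
it follows that the weak* closure of $D$ is contained in $D\cup\widetilde L\subseteq Y_K$.
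A second application of Lemma \ref{l5} gives $B_{X^*}\subseteq Y_K$.
\end{proof}
We turn to embeddings of $Y_K$. Assume that every member of $K$ is finite, that $Z^*$ is separable, and that
$T:Y_K\to Z^*$ is linear with
\begin{equation}
\label{e2} \|y\|\leq\|Ty\|\leq C\|y\| \qquad (y\in Y_K).
\end{equation}
Fix a non-principal ultrafilter $\uuu$ on $\nn$. Each $g\in F$ belongs to $F_j$ for all large $j$, and so we may define
\[ \Lambda g=w^*\text{-}\lim_{j\to\uuu}T\iota_j(g). \]
The operator $\Lambda:F\to Z^*$ has norm at most $C$. For $m\in\nn$ put
\[ O_m=\{\sigma\in K:\sigma\cap(m,\infty)\neq\varnothing\}, \]
\[ \eta_m=\sup\{\|\Lambda g\|: g\in F,\ \|g\|\leq 1 \text{ and } g=0 \text{ outside } O_m\}. \]
The open sets $O_m$ decrease to $\varnothing$. The next lemma is an instance of a known fact about operators on
spaces of vector-valued continuous functions (see \cite{BL}). We give the short proof.
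\begin{lem}
\label{l7} We have $\eta_m\to 0$.
\end{lem}
\begin{proof}
For $z\in B_Z$ and a clopen set $b\subseteq K$ let
\[ \nu_z(b)=\sup\{\langle\Lambda g,z\rangle: g\in F,\ \|g\|\leq 1 \text{ and } g=0 \text{ outside } b\}. \]
Since $F$ carries the supremum norm, $\nu_z$ is finitely additive. So it extends to a positive Radon measure on $K$ of mass at most $C$.
Every $g\in F$ has clopen support, whence $\eta_m\leq\sup_z\nu_z(O_m)$.

If $\eta_m$ does not tend to $0$, then the family $\{\nu_z:z\in B_Z\}$ is not uniformly countably additive,
and so it is not relatively weakly compact. By Grothendieck's criterion (see \cite[Chapter VII]{Di}) there are $\theta>0$, pairwise
disjoint open sets $G_i$ and points $z_i\in B_Z$ with $\nu_{z_i}(G_i)>\theta$. By regularity, we may take the sets $G_i$ clopen.
Hence there are disjointly supported $g_i\in F$ with $\|g_i\|\leq 1$ and $\|\Lambda g_i\|>\theta$.
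We have $\|\sum_{i\leq n}\pm\Lambda g_i\|\leq C$ for all $n$ and all choices of signs. By the Bessaga--Pe{\l}czy\'{n}ski
theorem $Z^*$ contains $c_0$, and therefore $\ell_\infty$ (see \cite[Chapter V]{Di}). This contradicts the separability of $Z^*$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{p2}]
(1) This is Lemma \ref{l6}.
\medskip

\noindent (2) Let $\Gamma$ be the countable set consisting of a symbol $*$ and of all triples $(j,\tau,u)$,
where $j\in\nn$, $\tau\subseteq[1,j]$ and $u$ is a finite sequence of pairs of positive integers.
Put $v^K_*=e_\varnothing$. For $\gamma=(j,\tau,u)$ put
\[ v^K_\gamma=\iota_j\big(\one_{\{\sigma\in K:\ \sigma\cap[1,j]=\tau\}}\,\delta_u\big) \]
if $u\in U_{j-1}$, and $v^K_\gamma=0$ otherwise. These vectors span $W$. The tree $U_j$ and the normed space $W_j$
depend only on the finite set $\{\sigma\cap[1,j]:\sigma\in K\}$. Hence, for every finitely supported
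$(c_\gamma)\in\mathbb{Q}^\Gamma$, the map $K\mapsto\|\sum c_\gamma v^K_\gamma\|$ is locally constant in the Vietoris topology.

A space $Y\in\sbs$ is isometric to some $Y_K$ if and only if there exist $K$ and $(y_\gamma)\in C(2^\nn)^\Gamma$
such that $Y=\overline{\mathrm{span}}\{y_\gamma:\gamma\in\Gamma\}$ and
$\|\sum c_\gamma y_\gamma\|=\|\sum c_\gamma v^K_\gamma\|$ for all such $(c_\gamma)$. Both conditions are Borel in
$\big(Y,K,(y_\gamma)\big)$; for the first one see \cite[Lemma 2.6]{Bos}. This proves (2).
\medskip

\noindent (3) Let $K=\sss_\xi$ and let $T$ satisfy (\ref{e2}). By Lemma \ref{l7}, we may choose
$n_1<n_2<\cdots$ with $\sum_k\eta_{n_k}\leq 1/4$. Put
\[ \ee_k=\sum_{i\geq k}\eta_{n_i} \quad\text{and}\quad H_\beta=d^\beta_{1/3}(CB_{Z^*}). \]
Let $\rho(t)$ denote the rank of $t$ in the tree $\sss_\xi$. We say that $u\in U$ \textit{lies over} a non-empty set
$t=\{k_1<\dots<k_r\}\in\sss_\xi$ if the first coordinates of its terms are $n_{k_1},\dots,n_{k_r}$.
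Such nodes exist because $\sss_\xi$ is spreading.
\medskip

\noindent \textsc{Claim.} \textit{If $u$ lies over $t$ and $\rho(t)\geq\beta$, then there is $z\in H_\beta$ with
$\|z-Te_u\|\leq\ee_{\max t}$.}
\medskip

\noindent \textit{Proof of the claim.} We use induction on $\beta$. For $\beta=0$ take $z=Te_u$.
The limit case follows from the weak* compactness of closed balls. Suppose that the claim holds for $\beta$ and that
$\rho(t)\geq\beta+1$. Write $l=\max t$, so that $m(u)=n_l$. Pick $k>l$ with $t\cup\{k\}\in\sss_\xi$ and $\rho(t\cup\{k\})\geq\beta$.
For all large $j$, the node $u_j=u^{\con}(n_k,j)$ belongs to $U$ and lies over $t\cup\{k\}$. So there are $z_j\in H_\beta$ with
\[ \|z_j-Te_{u_j}\|\leq\ee_k\leq\ee_{l+1}. \]
Let $z\in H_\beta$ be the weak* limit of $(z_j)$ along $\uuu$. By Lemma \ref{l4} and (\ref{e2}), we have
$\|z_j-z_{j'}\|\geq 1-2\ee_1\geq 1/2$ for $j\neq j'$. Hence $z\in H_{\beta+1}$.

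The set $a=a_{u_j}$ does not depend on $j$, and it is contained in $O_{n_l}$. By (\ref{e1}),
\[ w^*\text{-}\lim_{j\to\uuu}Te_{u_j}=Te_u-\Lambda(\one_a\delta_u). \]
The weak* lower semicontinuity of the norm now gives $\|z-Te_u\|\leq\ee_{l+1}+\eta_{n_l}=\ee_l$. \hfill $\lozenge$
\medskip

\noindent For every $\beta<\omega^\xi=\rho(\varnothing)$ there is a non-empty $t\in\sss_\xi$ with $\rho(t)\geq\beta$.
By the claim, $H_\beta=C\,d^\beta_{1/(3C)}(B_{Z^*})$ is non-empty. Therefore $\sz(Z)\geq\omega^\xi$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{t1}]
Let $A$ be the set in Proposition \ref{p2}(2). It is an analytic class of separable dual spaces. If a separable dual
$Z^*$ contained an isomorphic copy of each of its members, then the countable ordinal $\sz(Z)$ would be at least $\omega^\xi$
for every $1\leq\xi<\omega_1$. This is impossible.
\end{proof}


\section{Proof of Theorem \ref{t3}}

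We start with the James--Lindenstrauss construction. Let $V$ be a Banach space, let $(f_k)$ be a sequence in $V$
with $0<\inf_k\|f_k\|\leq\sup_k\|f_k\|<\infty$, and let $1<q<\infty$. For a scalar sequence $b$ and an interval $I$,
we write $Ib$ for the restriction of $b$ to $I$. For $b\in c_{00}$ put
\[ Qb=\sum_kb_kf_k \quad\text{and}\quad \|b\|=\sup\Big(\sum_s\|Q(I_sb)\|^q\Big)^{1/q}, \]
where the supremum is over all finite families $(I_s)$ of disjoint intervals. Let $E$ be the completion of $c_{00}$.
Then $Q$ extends to an operator $Q:E\to V$ of norm one.

The unit vectors $(e_k)$ form a bimonotone basis of $E$, with $\|e_k\|=\|f_k\|$. For disjoint intervals we have
\begin{equation}
\label{e3} \sum_s\|I_sb\|^q\leq\|b\|^q,
\end{equation}
and so the basis is boundedly complete. Let $Y\subseteq E^*$ be the closed span of the biorthogonal functionals $(e_k^*)$.
Then $(e_k^*)$ is a shrinking bimonotone basis of $Y$, and canonically $Y^*=E$ and $Y^{**}=E^*$.
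We call $(Y,E,Q)$ the \textit{triple associated with} $\big(V,(f_k),q\big)$.
By (\ref{e3}) and H\"{o}lder's inequality, vectors $y_1,\dots,y_n\in Y$ supported on disjoint intervals satisfy
\begin{equation}
\label{e4} \Big\|\sum_{i=1}^ny_i\Big\|\leq\Big(\sum_{i=1}^n\|y_i\|^p\Big)^{1/p}, \qquad \frac1p+\frac1q=1.
\end{equation}
When $M=\{0\}$ and $(f_k)$ is dense in the unit sphere of $V$, the following lemma is in \cite{L}.
\begin{lem}
\label{l8} Let $(Y,E,Q)$ be the triple associated with $\big(V,(f_k),q\big)$. Let $V^*=N\oplus M$, where $N$ and $M$ are
closed subspaces. Assume that $Q^*(M)\subseteq Y$ and that, for some constant $c$,
\begin{equation}
\label{e5} \dist(v^*,M)\leq c\,\limsup_k|v^*(f_k)| \qquad (v^*\in V^*).
\end{equation}
Then $Q^*$ is an isomorphism on $N$, and $Y^{**}=Y\oplus Q^*(N)$.
\end{lem}
\begin{proof}
We first show that $Y+Q^*(V^*)$ is dense in $E^*$. If not, there are $\Phi\in B_{E^{**}}$ vanishing on this subspace and
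$\zeta\in E^*$ with $\Phi(\zeta)>1$. By Goldstine's theorem, $\Phi$ is the weak* limit of a net $(b_\alpha)$ in $B_E\cap c_{00}$.
This net tends to $0$ coordinatewise, and $Qb_\alpha\to 0$ weakly in $V$. We may delete any fixed number of initial
coordinates without changing the limit or leaving $B_E$. Using Mazur's theorem, we therefore find successive finite intervals
$J_1<J_2<\cdots$ and vectors $b^i$ supported on $J_i$ with
\[ \|b^i\|\leq 1, \qquad \zeta(b^i)>1, \qquad \|Qb^i\|\leq 2^{-i}. \]
Let $b=b^1+\dots+b^n$, and let $(I_s)$ be disjoint intervals. Each $I_s$ meets at most two of the intervals $J_i$ without containing them. Hence
\[ \|Q(I_sb)\|\leq\sum_{i:\,J_i\subseteq I_s}2^{-i}+2\Big(\sum_{i=1}^n\|Q(I_sb^i)\|^q\Big)^{1/q}. \]
Taking the $\ell_q$ norm in $s$, we get $\|b\|\leq 1+2n^{1/q}$. For large $n$ this contradicts $\zeta(b)>n$.

Next, $y(e_k)\to 0$ for every $y\in Y$, while $(Q^*v^*)(e_k)=v^*(f_k)$. So
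\[ \limsup_k|v^*(f_k)|\leq\sup_k\|f_k\|\cdot\dist(Q^*v^*,Y). \]
By (\ref{e5}), the operator $V^*/M\to Y^{**}/Y$ induced by $Q^*$ is bounded below. We have seen that its range is dense,
and so it is an onto isomorphism. The lemma follows.
\end{proof}
We apply the construction three times.
\medskip

\noindent \textit{Step 1.} Start with the space $\rr$, the constant sequence $1$ and $q=2$. The resulting space $E$ is the
James space $J$. We denote its basis by $(s_n)$, and we write $\Sigma\in J^*$ for the summing functional. By Lemma \ref{l8},
\[ J^*=\overline{\mathrm{span}}\{s_n^*:n\in\nn\}\oplus\rr\Sigma. \]
The sums $s_1^*+\dots+s_n^*$ converge to $\Sigma$ in the weak* topology. The definition of the norm also gives
\begin{equation}
\label{e6} \Big\|\sum_{h=1}^i(-1)^hs_{n_h}\Big\|\leq\sqrt{i} \qquad (n_1<\dots<n_i).
\end{equation}

\noindent \textit{Step 2.} Now start with $J$, a dense sequence in its unit sphere and $q=5/4$. From now on, $(N,V,Q_0)$
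denotes the associated triple. So $N^*=V$, and $N$ satisfies (\ref{e4}) with $p=5$. The operator $Q_0:V\to J$ is onto,
since the image of the unit ball is dense in $B_J$. Lemma \ref{l8}, with the zero subspace in the role of $M$, gives
\[ N^{**}=V^*=N\oplus Q_0^*(J^*). \]
Fix $x_0\in N$ with $\|x_0\|=1$. Let $M$ be the closed span in $V^*$ of the vectors
\[ Q_0^*s_n^*\quad(n\in\nn) \qquad\text{and}\qquad Q_0^*\Sigma-x_0. \]
Then $M$ is the graph of a rank one operator from $Q_0^*(J^*)$ to $N$, and so $V^*=N\oplus M$. On the other hand,
\begin{equation}
\label{e7} x_0=w^*\text{-}\lim_n\Big(\sum_{i=1}^nQ_0^*s_i^*-(Q_0^*\Sigma-x_0)\Big)\in\overline{M}^{\,w^*}.
\end{equation}
Define $R:V\to J\oplus_\infty\rr$ by $Rv=\big(Q_0v,x_0(v)\big)$, and let $V_0=\ker R$. As $x_0\notin Q_0^*(J^*)=(\ker Q_0)^\perp$,
the operator $R$ is onto, and
\begin{equation}
\label{e8} V_0^\perp=Q_0^*(J^*)\oplus\rr x_0=M\oplus\rr x_0.
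\end{equation}
In particular, $V_0\neq\{0\}$. Fix $C\geq 1$ such that every $z\in J\oplus_\infty\rr$ has a preimage of norm at most $C\|z\|$.
Choose $w_n\in V$ with $Rw_n=(s_n,1)$ and $1\leq\|w_n\|\leq C$.
\medskip

\noindent \textit{Step 3.} Put $f_{2n}=w_n$. Let $(f_{2n-1})$ be a dense sequence in the unit sphere of $V_0$ in which every
term is repeated infinitely often. From now on, $(Y,E,Q)$ denotes the triple associated with $\big(V,(f_k),4\big)$.
This $Y$ is the space of Theorem \ref{t3}.
\begin{lem}
\label{l9} We have $Q^*(M)\subseteq Y$. The operator $Q^*$ is an isomorphism on $N$, and $Y^{**}=Y\oplus Q^*(N)$.
\end{lem}
\begin{proof}
Evaluating at the vectors $f_k$, we see that $Q^*Q_0^*s_n^*=e_{2n}^*$ and $Q^*(Q_0^*\Sigma-x_0)=0$. So $Q^*(M)\subseteq Y$.
In particular, $m(w_n)\to 0$ for every $m\in M$.

It remains to check (\ref{e5}). Let $v^*\in V^*$ and $r=\limsup_k|v^*(f_k)|$. The restriction of $v^*$ to $V_0$ has norm at most $r$.
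By the Hahn--Banach theorem and (\ref{e8}), we may write $v^*=m+tx_0+h$ with $m\in M$, $t\in\rr$ and $\|h\|\leq r$.
Evaluating at $w_n$ and letting $n\to\infty$, we get $|t|\leq(1+C)r$. Hence $\dist(v^*,M)\leq(2+C)r$, and Lemma \ref{l8} applies.
\end{proof}
The key fact is that $N$ admits no non-weakly compact operator into $Y$. It follows from the next estimate.
\begin{lem}
\label{l10} Let $(y_l)$ be a sequence in $Y$ converging weak* to a point $\zeta\in Y^{**}\setminus Y$. Then there is $c>0$
such that for every $n\in\nn$ there exist $l_1<\dots<l_{2n}$ with
\[ \Big\|\sum_{i=1}^{2n}(-1)^iy_{l_i}\Big\|\geq c\,n^{1/4}. \]
\end{lem}
\begin{proof}
Subtracting a fixed vector of $Y$ from all the terms, we may assume by Lemma \ref{l9} that $\zeta=Q^*x$ with $x\in N$ and $x\neq 0$.
Thus $\zeta(e_k)=x(f_k)$. There are two cases.
\begin{enumerate}
\item[(I)] The functional $x$ does not vanish on $V_0$. Then there is an infinite set $L$ of odd integers on which $f_k$ is constant
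and $x(f_k)=t\neq 0$.
\item[(II)] The functional $x$ vanishes on $V_0$. By (\ref{e8}) we have $x=tx_0$ with $t\neq 0$. Let $L$ be the set of even integers.
Then $x(f_k)=t$ for $k\in L$, and $x(f_k)=0$ for odd $k$.
\end{enumerate}
Fix $n$, and put $B=2C\sqrt{n}$ and $\theta=|t|/(8n)$. We shall construct integers $l_1<\dots<l_{2n}$ and
$k_1<k_1'<\dots<k_{2n}<k'_{2n}$, with $k_i\in L$ and $k_i'$ odd, and vectors
\[ b^i=(-1)^{i+1}e_{k_i}+\lambda_ie_{k_i'}\in E, \]
so that the following hold for every $i$.
\begin{enumerate}
\item[(a)] $\zeta(b^i)=(-1)^{i+1}t$ and $\|Q(b^1+\dots+b^i)\|\leq B$.
\item[(b)] $|y_{l_i}(b^h)-\zeta(b^h)|\leq\theta$ for $h<i$.
\item[(c)] $|y_{l_h}(b^i)|\leq\theta$ for $h\leq i$.
\end{enumerate}
At step $i$, first choose $l_i$ so large that (b) holds. Then choose $k_i\in L$, beyond the indices already used, so that
$|y_{l_h}(e_k)|\leq\theta/(4B)$ for all $h\leq i$ and $k\geq k_i$. In case (I) take $\lambda_i=0$ and any odd $k_i'>k_i$.
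Then $Q(b^1+\dots+b^i)$ is either $f_{k_1}$ or $0$, and (a) holds. In case (II) consider
\[ v=Q(b^1+\dots+b^{i-1})+(-1)^{i+1}f_{k_i}. \]
The vectors $f_{k_h'}$ belong to $\ker R$, and so $Rv=\sum_{h\leq i}(-1)^{h+1}(s_{k_h/2},1)$. By (\ref{e6}),
\[ \dist(v,V_0)\leq C\|Rv\|\leq C\sqrt{2n}<B. \]
The scalar multiples of the vectors $f_k$, with $k>k_i$ odd, are dense in $V_0$. Hence there are an odd $k_i'>k_i$ and a scalar $\lambda_i$ with
$\|v+\lambda_if_{k_i'}\|\leq B$. As $\zeta(e_{k_i'})=0$, condition (a) holds. Moreover, $|\lambda_i|\leq B+\|v\|\leq 3B$.
So in both cases (c) holds too, and the construction is complete.

Let $b=b^1+\dots+b^{2n}$. By (a), we have $\|Q([1,r]b)\|\leq B+C\leq 2B$ for every $r$. So $\|Q(Ib)\|\leq 4B$ for every interval $I$.
As $b$ has at most $4n$ non-zero coordinates,
\[ \|b\|\leq 4B(4n)^{1/4}\leq 12\,C\,n^{3/4}. \]
By (b) and (c), the number $y_{l_i}(b)$ is within $2n\theta$ of $\sum_{h<i}\zeta(b^h)$. This sum equals $t$ for even $i$, and $0$ for odd $i$. Therefore
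\[ \Big|\sum_{i=1}^{2n}(-1)^iy_{l_i}(b)\Big|\geq n|t|-4n^2\theta=\frac{n|t|}{2}. \]
The lemma follows with $c=|t|/(24C)$.
\end{proof}
\begin{lem}
\label{l11} Every bounded operator $S:N\to Y$ satisfies $S^{**}(N^{**})\subseteq Y$.
\end{lem}
\begin{proof}
Suppose that $S^{**}x^{**}\notin Y$ for some $x^{**}\in B_{N^{**}}$. Since $N^*$ is separable, there is a sequence $(x_l)$ in $B_N$
converging weak* to $x^{**}$. Passing to a subsequence, we find integers $0=r_0<r_1<\cdots$ such that, with respect to the basis of $N$,
\[ \big\|[1,r_{l-1}](x_l-x^{**})\big\|\leq 2^{-l} \quad\text{and}\quad \big\|(r_l,\infty)x_l\big\|\leq 2^{-l}. \]
The basis is bimonotone. So for $l<l'$ the vector $x_{l'}-x_l$ is within $4\cdot 2^{-l}$ of its restriction to $(r_{l-1},r_{l'}]$, and
this restriction has norm at most $2$. By (\ref{e4}) with $p=5$, for all $l_1<\dots<l_{2n}$ we have
\[ \Big\|\sum_{i=1}^{2n}(-1)^ix_{l_i}\Big\|\leq 2n^{1/5}+4. \]
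Apply Lemma \ref{l10} to the sequence $(Sx_l)$, which converges weak* to $S^{**}x^{**}$. We get $c>0$ such that
$c\,n^{1/4}\leq\|S\|(2n^{1/5}+4)$ for every $n$. This is a contradiction.
\end{proof}
\begin{proof}[Proof of Theorem \ref{t3}]
The space $Y$ has a shrinking basis. By Lemma \ref{l9}, it is complemented in $Y^{**}$, and $Y^{**}\cong Y\oplus N$ is separable.

Suppose that $Y$ is isomorphic to a dual space. Then $Y^{**}=Y\oplus H$ for some weak* closed subspace $H$.
Let $P$ be the projection of $Y^{**}$ onto $Y$ with kernel $H$, and let $S=PQ^*|_N:N\to Y$. Recall that $N^{**}=V^*$, and consider the operator
\[ \Psi=Q^*-S^{**}:N^{**}\to Y^{**}. \]
It is weak* to weak* continuous, and $\Psi(N)\subseteq H$. Since $N$ is weak* dense in $N^{**}$ and $H$ is weak* closed,
$\Psi(N^{**})\subseteq H$. On the other hand, $\Psi(M)\subseteq Y$ by Lemmas \ref{l9} and \ref{l11}.
Hence $\Psi$ vanishes on $M$. By (\ref{e7}) and weak* continuity, $\Psi x_0=0$, that is,
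\[ Q^*x_0=Sx_0\in Y. \]
But $x_0$ is a non-zero vector of $N$, and this contradicts Lemma \ref{l9}.
\end{proof}


\section{Further consequences}

The first part of (P1) fails in the following strong form.
\begin{cor}
\label{c12} For every analytic set $B\subseteq\sd$ there is a compact set $K$ such that the separable dual space $Y_K$
does not embed into $X^*$ for any $X\in B$. In particular, there is no Borel map $K\mapsto X_K\in\sbs$ with $X_K^*\cong Y_K$ for all $K$.
\end{cor}
\begin{proof}
The Szlenk index is a co-analytic rank on $\sd$ \cite[Theorem 4.11]{Bos}. By boundedness (see \cite[Section 35]{Ke}), there is
$1\leq\xi<\omega_1$ with $\sz(X)<\omega^\xi$ for all $X\in B$. Take $K=\sss_\xi$ and apply Proposition \ref{p2}(3).
For the last assertion, note that the range of such a map would be an analytic subset of $\sd$.
\end{proof}
\begin{rem}
The obstruction in Theorem \ref{t1} is specific to dual spaces. No $Y_K$ contains $c_0$, so by \cite{D2} a single non-universal
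separable space contains all of them.
\end{rem}
\begin{rem}
In \cite[Remark 1]{D1} it is asked whether the preduals of the members of an analytic class form an analytic class, under the assumption that
the preduals of each single member have bounded rank. Proposition \ref{p2} estimates the Szlenk indices of preduals
from below only, and it does not settle that question.
\end{rem}
Finally, Theorem \ref{t3} shows that a dual summand cannot be cancelled, and that bounded completeness is not inherited by complemented subspaces.
\begin{cor}
\label{c13} There exist Banach spaces $Y$ and $N$, both with a basis, such that the following hold.
\begin{enumerate}
\item[(1)] The spaces $N$ and $Y\oplus N$ are isomorphic to separable dual spaces, but $Y$ is not.
\item[(2)] The space $Y\oplus N$ has a boundedly complete basis, but $Y$ has no boundedly complete finite-dimensional decomposition.
\end{enumerate}
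\end{cor}
\begin{proof}
Let $Y$ and $N$ be as in Section 3. The subspace $Q_0^*(J^*)$ is a weak* closed complement of $N$ in $N^{**}$, so $N$ is isomorphic to a dual.
Also $Y\oplus N\cong E^*$, and (1) follows from Theorem \ref{t3}. As $E^*$ has a basis, $E$ has a shrinking basis by \cite{JRZ}.
Hence $E^*$ has a boundedly complete basis. A space with a boundedly complete finite-dimensional decomposition is isomorphic to a dual,
and so $Y$ has no such decomposition.
\end{proof}


\end{document}
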